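\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exam}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\fg{{\mathfrak g}}
\def\fv{{\mathfrak v}}
\def\o{{\omega}}
\def\d{{\delta}}
\def\ve{{\varepsilon}}
\def\la{{\langle}}
\def\ra{{\rangle}}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\loc{{\rm loc}}

\begin{document}

\title[Uniform restricted spectral gap]
{Differences of Small Step and a Uniform Restricted Spectral Gap in Simple Lie Groups of Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{restricted spectral gap, modulus of continuity, unitary representation,
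elementary matrices, stationary measure}
\subjclass[2020]{22D10, 22E46, 41A17, 60B15}

\begin{abstract}
In every simple Lie group of real rank at least two, a bounded number of
elements, arbitrarily close to the identity, is shown to have a restricted
spectral gap that does not deteriorate as the elements approach the identity.
In $SL_n(\RR)$, $n\ge3$, two explicit unipotent matrices depending on a real
parameter $t$ suffice, with no arithmetic condition on $t$. The proof bounds the
modulus of continuity of a vector in any unitary representation, at the scale
$\exp(-C\log^2(1/t))$, by boundedly many differences of step $t$. For the two
matrices this scale is sharp up to a factor $\log\log(1/t)$ in the exponent, and
the associated stationary measures have densities with $c/t$ continuous derivatives.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic question about a finite subset $T$ of a Lie group $G$ is whether a
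function that is nearly invariant under $T$ must be nearly invariant under a
whole neighborhood of the identity. We study this question when $T$ is very close
to the identity and has a bounded number of elements. Fix a norm on the Lie
algebra $\fg$ of $G$, the operator norm if $G=SL_n(\RR)$, and write
$$
   B_\d:=\{\exp Y: Y\in\fg,\ \|Y\|\le\d\}.
$$

\subsection{Restricted spectral gap}
Spectral gaps for dense subgroups with algebraic entries were obtained by Bourgain
and Gamburd \cite{BG} in $SU(2)$ and by Benoist and de Saxc\'e \cite{BS} in all
compact simple Lie groups. Elements close to the identity hardly move a slowly
varying function, so for them one can only ask for a gap at high frequencies.
Such a gap was first found by Bourgain and Yehudayoff \cite{BY} for the action of
$SL_2(\RR)$ on the projective line.

The general result is due to Boutonnet, Ioana and Salehi Golsefidy
\cite[Theorem B]{BIS}. Let $G$ be a connected simple Lie group, $\Gamma$ a dense
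subgroup whose adjoint matrices have algebraic entries, and $B\subset G$ a
relatively compact measurable set. They prove that for every $\ve>0$ there are a
finite set $T\subset\Gamma\cap B_\ve$ and a finite dimensional space
$W\subset L^2(B)$ such that
\begin{equation}\label{eq:BIS}
  \|\mu_T*f\|_2\le\tfrac12\|f\|_2,\quad f\in L^2(B)\ominus W,
  \qquad \mu_T:=\frac1{2|T|}\sum_{g\in T}(\d_g+\d_{g^{-1}}).
\end{equation}
The size of their set is bounded by a power of $1/\ve$. This growth is built into
the method: the Diophantine condition on which it rests, in the form given by
Kogler \cite{Ko}, forces $|T|\ge\ve^{-c}$. The work leaves open whether
\eqref{eq:BIS} can hold with $|T|$ bounded as $\ve\to0$. To our knowledge no such
family of sets has been exhibited in any simple Lie group.

We show that it can in every simple Lie group of real rank at least two
(Corollary \ref{cor:BIS}). In $SL_n(\RR)$, $n\ge3$, a uniform gap is already
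produced by the two matrices
\begin{equation}\label{eq:ab}
  a_t:=I+tN,\qquad b_t:=I+tE_{n,1},\qquad N:=E_{1,2}+\cdots+E_{n-1,n},
\end{equation}
where $E_{i,j}$ are the matrix units. The gap is bounded below independently of
$t\in(0,\frac12]$, and $t$ may be transcendental, even a Liouville number.

Two limitations should be stated. Our method does not apply to compact groups or
to groups of real rank one, where the question remains open. Moreover, we choose
the elements ourselves. They can be taken in $SL_n(\QQ)$, for instance, but not in
an arbitrary prescribed dense subgroup.

\subsection{Moduli of continuity}
Let $\pi$ be a continuous unitary representation of $G$ and $f$ a vector in its
space. For $g\in G$, $T\subset G$ and $\d>0$, put
$$
  |g|_f:=\|\pi(g)f-f\|,\qquad \o(f;T):=\sup_{g\in T}|g|_f,\qquad
  \o(f,\d):=\o(f;B_\d).
$$
The last quantity is the modulus of continuity of $f$. The spectral gap will be
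deduced from the inequality
\begin{equation}\label{eq:main}
   \o\big(f,e^{-C\log^2(1/t)}\big)\le C\,\o(f;T_t),\qquad 0<t\le\tfrac12,
\end{equation}
in which $T_t\subset B_{Ct}$ has bounded size and $C$ depends only on $G$.
Nothing of the kind holds on $\RR^d$, since any finite set of translations is
almost trivial on characters of arbitrarily high frequency. The small scale on the
left is also unavoidable. In $SL_n(\RR)$ no power of $t$ can replace it, whichever
sets of bounded size are used.

Our proof builds on the technique of Burger \cite{Bu} and Shalom \cite{Sh} for the
relative property (T) of $SL_2(\ZZ)\ltimes\ZZ^2$ and of its analogue over $\ZZ[t]$.
They study the spectral measure of a vector on the dual of the abelian normal
subgroup, using in the polynomial case a valuation on that dual. Their arguments
need the elementary matrices with entry $1$, which are far from the identity.
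The closest earlier result that does without them is Ozawa's \cite{Oz}. By a
different method he obtains a substitute for property (T) for elementary groups of
large rank over commutative rings without identity, and deduces uniform expansion
of their finite quotients. Our new ingredient is a replacement for the valuation.
To a real frequency $z$ we attach the first index $j$ at which the distance from
$t^jz$ to the integers exceeds a threshold that decays geometrically in $j$.
We show that this index is lowered by most members of a fixed finite family of
small unipotent elements.

\subsection{Stationary measures}
Finitely supported measures whose stationary measure on the flag variety has a
$C^m$ density were constructed by Bourgain \cite{Bo} for $SL_2(\RR)$, and in general
by Benoist and Quint \cite{BQ}, Lequen \cite{Le} and Kogler \cite{Ko}. Kittle
\cite{Ki} gave absolutely continuous examples with two atoms in $PSL_2(\RR)$;
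see also \cite{DF}. These constructions rely on a Diophantine condition or on a
spectral gap inside a compact subgroup. We obtain from \eqref{eq:main} that the
stationary measure of $\frac12(\d_{a_t}+\d_{b_t})$ has a density of class
$C^{\lfloor c/t\rfloor}$ for every small $t$, without exception.

\subsection{Organization of the paper}
There are three parts. The inequality \eqref{eq:main} is proved in Part 1 and
applied to averaging operators in Part 2. Part 3 shows that its scale cannot be
much improved.

The letters $c$ and $C$ stand for positive constants that may change at each
occurrence. They never depend on $t$, $\pi$ or $f$. We use without comment the
relations $|gh|_f\le|g|_f+|h|_f$ and $|g^{-1}|_f=|g|_f$. The distance from
$x\in\RR$ to $\ZZ$ is denoted by $\la x\ra$; it is even and subadditive.

\part{Estimates for the Modulus of Continuity}

In Section 2 we bound the differences along a single one-parameter subgroup.
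In Section 3 we pass to a neighborhood of the identity, first in a general group
of higher rank and then in $SL_n(\RR)$ with two generators.

\section{Differences along a One-Parameter Subgroup}

\subsection{Admissible quadruples}
In this section $G$ is an arbitrary Lie group.

\begin{defn}\label{def:adm}
Let $d\in\{1,2\}$. A quadruple $(X,Z,U,L)$ of elements of $\fg$ is admissible of
order $d$ if $X$ and $Z$ lie in an abelian subalgebra $\fv$ that is invariant under
$\ad U$ and $\ad L$, and
$$
  (\ad U)^dX=Z,\quad [U,Z]=0,\qquad (\ad L)^dZ=X,\quad [L,X]=0.
$$
\end{defn}

The definition is unchanged when $(X,U)$ and $(Z,L)$ are interchanged.
We fix the constants
$$
  K:=d\cdot16^{2^d},\qquad J:=dK,\qquad \theta:=\tfrac12(4K)^{-d},\qquad
  \eta_0:=2^{-d-1}\theta .
$$
For $0<t\le\frac12$ we define
$$
  \Sigma_t:=\big\{\exp(t^lY): Y\in\{X,Z,U,L\},\ 1\le l\le J\big\},\qquad
  \rho(t):=t^{\lceil\log_2(1/t)\rceil}.
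$$
Note that $\rho(t)\ge e^{-3\log^2(1/t)}$.

\begin{thm}\label{thm:line}
There is an absolute constant $C$ such that, for every admissible quadruple,
every $0<t\le\frac12$, and all $\pi$ and $f$,
$$
   |\exp(sZ)|_f\le C\,\o(f;\Sigma_t),\qquad |s|\le\rho(t).
$$
\end{thm}

It will matter later that $C$ does not depend on the quadruple.

\subsection{Two lemmas on real numbers}
Fix $0<t\le\frac12$. For $z\in\RR$ and $0<\eta\le\eta_0$, let
$$
  M(z):=\sup_{j\ge1}2^j\la t^jz\ra,\qquad
  \phi(z)=\phi_\eta(z):=\min\{j\ge1:\la t^jz\ra>2^{-j}\eta\},
$$
with $\min\emptyset=\infty$. Thus $\phi_\eta(z)<\infty$ if and only if $M(z)>\eta$.

\begin{lem}\label{lem:tail}
For every $z\in\RR$, $\min\{1,\rho(t)|z|\}\le M(z)$.
\end{lem}

\begin{proof}
Let $j_0=\lceil\log_2(1/t)\rceil$. If $t^{j_0}|z|\le\frac12$, then
$M(z)\ge\la t^{j_0}z\ra=\rho(t)|z|$. Otherwise let $j>j_0$ be the first index with
$t^j|z|\le\frac12$. Then $\la t^jz\ra=t^j|z|>t/2$, so that
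$M(z)>2^{j-1}t\ge2^{j_0}t\ge1$.
\end{proof}

The next lemma is the heart of the matter. For
$k=(k_1,\ldots,k_d)\in\{1,\ldots,K\}^d$, set
$$
   p_k:=4t(k_1+\cdots+k_d),\qquad q_k:=t^{k_1}+\cdots+t^{k_d}.
$$
The steps $p_k$ will serve when the first threshold is crossed by a small amount,
and the steps $q_k$ when it is crossed by a large amount.

\begin{lem}\label{lem:key}
Let $0<\eta\le\eta_0$, and let $z\in\RR$ satisfy $J<j:=\phi(z)<\infty$. Put
$s_k=p_k$ for all $k$ if $\la t^jz\ra\le\theta$, and $s_k=q_k$ for all $k$
otherwise. Then, for every real polynomial $F(s)=zs^d/d!+\cdots$ of degree $d$,
$$
    \#\{k:\phi(F(s_k))\ge j\}\le K^d/16 .
$$
\end{lem}

\begin{proof}
Let $D$ be the set to be counted. We first show that $D$ contains no box
$\prod_{i=1}^d\{k_i,k_i'\}$ with $k_i>k_i'$ for all $i$. Suppose that it does.
The alternating sum of $F(s_k)$ over the $2^d$ vertices is a $d$-th difference of
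$F$. It equals $h_1\cdots h_dz$, where $h_i=4t(k_i-k_i')$ in the first case and
$h_i=t^{k_i}-t^{k_i'}$ in the second. Since each vertex belongs to $D$,
\begin{equation}\label{eq:box}
   \la t^lh_1\cdots h_dz\ra\le2^{d-l}\eta,\qquad 1\le l<j.
\end{equation}

{\it Case 1.} $\la t^jz\ra\le\theta$. Here $h_1\cdots h_d=mt^d$ with an integer
$4^d\le m\le(4K)^d$. Since $m\la t^jz\ra\le\frac12$,
$$
    \la mt^jz\ra=m\la t^jz\ra>4^d2^{-j}\eta .
$$
This contradicts \eqref{eq:box} with $l=j-d$.

{\it Case 2.} $\la t^jz\ra>\theta$. Let $r=k_1+\cdots+k_d\le J$. The product
$h_1\cdots h_d$ is the sum of $t^r$ and of $2^d-1$ terms $\pm t^{r'}$ with
$0<r'<r$. Take $l=j-r\ge1$. By the minimality of $j$, we have
$\la t^{l+r'}z\ra\le\eta$ for each such term. Hence \eqref{eq:box} gives
$$
    \la t^jz\ra\le2^d\eta+(2^d-1)\eta<2^{d+1}\eta_0=\theta,
$$
again a contradiction.

The conclusion follows by the standard count of boxes (cf.\ \cite{Er}).
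Let $\kappa=\#D/K^d$, and choose all $k_i,k_i'$ independently and uniformly in
$\{1,\ldots,K\}$. By $d$ applications of the Cauchy--Schwarz inequality,
$\prod_i\{k_i,k_i'\}\subset D$ with probability at least $\kappa^{2^d}$. This event
requires $k_i=k_i'$ for some $i$. Therefore $\kappa^{2^d}\le d/K=16^{-2^d}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:line}}
Write $\ve=\o(f;\Sigma_t)$. By the spectral theorem, there is a projection valued
measure $E$ on the dual space $\fv^*$ such that
$$
    \pi(\exp Y)=\int_{\fv^*}e^{2\pi i\xi(Y)}\,dE(\xi),\qquad Y\in\fv .
$$
Let $\nu(A):=\|E(A)f\|^2$, a finite measure. If $\Ad(g)$ preserves $\fv$, set
$(g\xi)(Y):=\xi(\Ad(g)^{-1}Y)$. Then $\pi(g)E(A)\pi(g)^{-1}=E(gA)$, so that
$\|E(A)f\|=\|E(gA)\pi(g)f\|\le\|E(gA)f\|+|g|_f$. Consequently,
\begin{equation}\label{eq:quasi}
     \nu(A)\le2\nu(gA)+2|g|_f^2 .
\end{equation}
We write $x=\xi(X)$ and $z=\xi(Z)$. For $g=\exp(sU)$, Definition \ref{def:adm}
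shows that
\begin{equation}\label{eq:action}
   (g^{-1}\xi)(Z)=z,\qquad (g^{-1}\xi)(X)=F_\xi(s),
\end{equation}
where $F_\xi(s)=zs^d/d!+\cdots$ is a polynomial of degree at most $d$.

Fix $0<\eta\le\eta_0$ and let
$$
  \Omega:=\{\xi:\min\{\phi(x),\phi(z)\}<\infty\},\qquad
  \Omega_0:=\{\xi:\min\{\phi(x),\phi(z)\}\le J\}.
$$
The set $\Omega\setminus\Omega_0$ is covered by the two Borel sets
\begin{align*}
  A_1&:=\{\xi: J<\phi(z)<\infty,\ \phi(x)\ge\phi(z),\ \la t^{\phi(z)}z\ra\le\theta\},\\
  A_2&:=\{\xi: J<\phi(z)<\infty,\ \phi(x)\ge\phi(z),\ \la t^{\phi(z)}z\ra>\theta\},
\end{align*}
together with the sets $A_3,A_4$ obtained by interchanging $x$ and $z$.

Consider $A_1$, and let $g_k=\exp(p_kU)$. This is a power of $\exp(tU)$ with
exponent at most $4J$, so $|g_k|_f\le4J\ve$. Suppose that $\xi\in g_kA_1$.
By \eqref{eq:action}, the coordinate $z$ of $\xi$ falls under the first case of
Lemma \ref{lem:key}, and $\phi(F_\xi(p_k))\ge\phi(z)$. In particular $\xi\in\Omega$,
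and the lemma shows that $\xi$ lies in at most $K^d/16$ of the sets $g_kA_1$. Hence
$$
    \sum_k\nu(g_kA_1)\le\frac{K^d}{16}\,\nu(\Omega).
$$
Averaging \eqref{eq:quasi} over $k$, we obtain
$$
     \nu(A_1)\le\tfrac18\nu(\Omega)+32J^2\ve^2 .
$$
The same bound holds for $A_2$, by using $g_k=\exp(q_kU)$, which is a product of
$d$ elements of $\Sigma_t$. It holds for $A_3$ and $A_4$ with $L$ in place of $U$.
Adding the four bounds and absorbing $\frac12\nu(\Omega)$ on the left gives
$\nu(\Omega)\le2\nu(\Omega_0)+256J^2\ve^2$.

Put $M_0(\xi):=\max_{1\le j\le J}2^j\max\{\la t^jx\ra,\la t^jz\ra\}$. We have shown that
$$
   \nu\{M(z)>\eta\}\le2\nu\{M_0>\eta\}+256J^2\ve^2,\qquad 0<\eta\le\eta_0 .
$$
Multiplying by $2\eta$ and integrating over $(0,\eta_0)$ yields
$$
   \int\min\{M(z),\eta_0\}^2\,d\nu\le2\int M_0^2\,d\nu+256J^2\eta_0^2\ve^2 .
$$
Since $4\la y\ra\le|e^{2\pi iy}-1|$ and $\exp(t^jX),\exp(t^jZ)\in\Sigma_t$ for
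$j\le J$, the integral on the right is at most $4^J\ve^2$.
Finally, if $|s|\le\rho(t)$, then by Lemma \ref{lem:tail}
$$
  |e^{2\pi isz}-1|\le2\pi\min\{1,\rho(t)|z|\}\le\frac{2\pi}{\eta_0}\min\{M(z),\eta_0\}.
$$
Squaring and integrating against $\nu$ gives $|\exp(sZ)|_f^2\le C\ve^2$. \qed

\section{Differences in a Neighborhood of the Identity}

\subsection{Groups of higher rank}
We need the following standard fact \cite[Section 1.6]{BHV}: a simple real Lie
algebra of real rank at least two contains a subalgebra isomorphic to
$\mathfrak{sl}_3(\RR)$ or to $\mathfrak{sp}_4(\RR)$.

\begin{thm}\label{thm:higher}
Let $G$ be a connected Lie group whose Lie algebra is simple of real rank at least
two. There is a constant $C$ with the following property. For each $0<t\le\frac12$
there is a set $T_t\subset B_{Ct}$, with $|T_t|\le C$, such that \eqref{eq:main}
holds for all $\pi$ and $f$.
\end{thm}

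\begin{proof}
In $\mathfrak{sl}_3(\RR)$, the quadruple $(E_{2,3},E_{1,3},E_{1,2},E_{2,1})$ is
admissible of order $1$, with $\fv$ spanned by its first two entries.

The algebra $\mathfrak{sp}_4(\RR)$ contains the semidirect product of
$\mathfrak{gl}_2(\RR)$ with the abelian algebra $\fv$ of symmetric $2\times2$
matrices, where $[A,S]=AS+SA^{\mathsf T}$. Take $X=E_{2,2}$ and $Z=2E_{1,1}$ in
$\fv$, and $U=E_{1,2}$ and $L=\frac12E_{2,1}$ in $\mathfrak{gl}_2(\RR)$. This
quadruple is admissible of order $2$.

Thus $\fg$ contains an admissible quadruple with $Z\ne0$. The span of $\Ad(G)Z$ is
a nonzero ideal, so there are $h_1,\ldots,h_{\dim\fg}\in G$ for which the vectors
$Z_i=\Ad(h_i)Z$ form a basis of $\fg$. Let
$$
     T_t:=\bigcup_i h_i\Sigma_th_i^{-1}.
$$
Then $T_t\subset B_{Ct}$ and $|T_t|\le4J\dim\fg$. Theorem \ref{thm:line}, applied to
the conjugate quadruples, gives $|\exp(sZ_i)|_f\le C\o(f;T_t)$ for $|s|\le\rho(t)$.
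By the inverse function theorem, every element of $B_{c\rho(t)}$ is a product
$\prod_i\exp(s_iZ_i)$ with $|s_i|\le\rho(t)$. The result follows by subadditivity.
\end{proof}

\subsection{Two generators in $SL_n(\RR)$}
Pairs of the form \eqref{eq:ab} with an integer parameter are used in \cite{Me} to
generate subgroups of finite index in $SL_n(\ZZ)$. For a small parameter we have
the following.

\begin{thm}\label{thm:two}
Let $G=SL_n(\RR)$, $n\ge3$. Then \eqref{eq:main} holds for all $\pi$ and $f$ with
$T_t=\{a_t,b_t\}$ and a constant $C$ that depends only on $n$.
\end{thm}

\begin{proof}
Let $h=\operatorname{diag}(t,t^2,\ldots,t^n)$ and $\tau=t^n$. Then
$$
   ha_th^{-1}=a:=I+N,\qquad hb_th^{-1}=b:=I+\tau E_{n,1},\qquad
   hB_\d h^{-1}\subset B_{t^{1-n}\d}.
$$
After replacing $\pi(g)$ by $\pi(h^{-1}gh)$, it is therefore enough to prove
\eqref{eq:main} for the set $\{a,b\}$. Write $\ve=\max\{|a|_f,|b|_f\}$ and
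$m=n-2\ge1$.

{\it Step 1.} For $i,j\in\ZZ$ define the columns $u_j=a^je_n$ and the rows
$w_i=e_1^{\mathsf T}a^{-i}$. Then $w_iu_j=\binom{j-i}{n-1}$, and in particular
\begin{equation}\label{eq:pairing}
  w_iu_j=0\quad(0\le j-i\le m),\qquad w_iu_{i+m+1}=1,\qquad w_iu_{i-1}=(-1)^{n-1}.
\end{equation}
For $0\le j-i\le m$, let $Y_{j,i}:=u_jw_i$ and
$y_{j,i}(s):=I+sY_{j,i}=\exp(sY_{j,i})$. We have $b=y_{0,0}(\tau)$ and
$a\,y_{j,i}(s)a^{-1}=y_{j+1,i+1}(s)$.

If $P^2=Q^2=QP=0$, the group commutator of $I+P$ and $I+Q$ is $I+PQ$.
Hence \eqref{eq:pairing} gives
\begin{align}
  [y_{j+1,j+1}(r),y_{j,i}(s)]&=y_{j+1,i}((-1)^{n-1}rs),\qquad 0\le j-i<m,\label{eq:c1}\\
  [y_{m,0}(r),y_{m+1,m}(s)]&=y_{m,m}(rs).\label{eq:c2}
\end{align}
Let $\lambda(s):=|y_{0,0}(s)|_f$, an even function with $\lambda(\tau)\le\ve$.
Induction on $j-i$, using \eqref{eq:c1} with $r=\tau$, shows that
\begin{equation}\label{eq:yji}
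   |y_{j,i}(\tau^{j-i}s)|_f\le C(\ve+\lambda(s)),\qquad
   0\le i\le n-1,\quad 0\le j-i\le m .
\end{equation}
Put $\sigma:=\tau^n$. By \eqref{eq:c2}, $y_{m,m}(\sigma s)$ is the commutator of
$y_{m,0}(\tau^{m+1})$ and $y_{m+1,m}(\tau s)$. Thus
$\lambda(\sigma s)\le C(\ve+\lambda(s))$ by \eqref{eq:yji}, and so
\begin{equation}\label{eq:powers}
    \lambda(\tau\sigma^l)\le C\ve,\qquad 0\le l\le J,
\end{equation}
where $J$ is the constant of Section 2 for $d=1$.

{\it Step 2.} Define
$$
  X=\tau^2Y_{m+1,m},\quad Z=\tau Y_{m,m},\quad
  U=\tau^{-1}Y_{m,0},\quad L=(-1)^{n-1}\tau Y_{m+1,m+1}.
$$
By \eqref{eq:pairing},
$$
  [X,Z]=[U,Z]=[L,X]=0,\qquad [U,X]=Z,\qquad [L,Z]=X,
$$
so the quadruple is admissible of order $1$. Since
$\tau^{-1}\sigma^l=\tau^m\cdot\tau\sigma^{l-1}$, the estimates \eqref{eq:yji} and
\eqref{eq:powers} give $\o(f;\Sigma_\sigma)\le C\ve$.

We apply Theorem \ref{thm:line} with $\sigma$ in place of $t$. After conjugation
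by $a^{-m}$, it shows that $\lambda(s)\le C\ve$ for $|s|\le\tau\rho(\sigma)$.
By \eqref{eq:yji} once more,
\begin{equation}\label{eq:allY}
   |y_{j,i}(s)|_f\le C\ve,\qquad |s|\le r:=\tau^{n-1}\rho(\sigma),
\end{equation}
for $0\le i\le n-1$ and $0\le j-i\le m$.

{\it Step 3.} The vectors $e_n$ and $e_1^{\mathsf T}$ are cyclic for $a$ and
$a^{-1}$, respectively. Hence $w_0,\ldots,w_{n-1}$ are linearly independent, and
$u_i,\ldots,u_{i+m}$ is a basis of $\ker w_i$. Let $v_0,\ldots,v_{n-1}$ be the basis
of $\RR^n$ dual to the $w_i$; it does not depend on $t$. For $k\ne i$ we can write
$v_k=\sum_{j=i}^{i+m}c_ju_j$, and then
$$
     I+sv_kw_i=\prod_{j=i}^{i+m}y_{j,i}(c_js).
$$
So \eqref{eq:allY} extends to all elementary matrices in the basis $(v_k)$ whose
off-diagonal entry is at most $cr$ in absolute value.

It remains to factor a general element into matrices acting in coordinate planes
and to add up the differences, as is done for rotations in
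\cite[proof of Lemma 3.2]{DX}. By Gaussian elimination, an element of $B_{cr^2}$ is
a product of boundedly many elementary matrices with entries $O(cr^2)$ and a
diagonal matrix within $O(cr^2)$ of $I$. The diagonal matrix is a product of $n-1$
matrices $\operatorname{diag}(\beta,\beta^{-1})$ in coordinate planes. Writing
$\beta=1+xy$ with $|x|=|y|$, we have
$$
 \begin{pmatrix}\beta&0\\0&\beta^{-1}\end{pmatrix}=
 \begin{pmatrix}1&0\\-y/\beta&1\end{pmatrix}
 \begin{pmatrix}1&x\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\y&1\end{pmatrix}
 \begin{pmatrix}1&-x/\beta\\0&1\end{pmatrix}.
$$
Consequently $\o(f,cr^2)\le C\ve$ if $c$ is small enough. Since $\sigma=t^{n^2}$,
we have $cr^2\ge e^{-C\log^2(1/t)}$, which completes the proof.
\end{proof}

\part{Averaging Operators}

In this part $G$ and $T_t$ are as in Theorem \ref{thm:higher} or as in Theorem
\ref{thm:two}. We fix a closed subgroup $H$ and a smooth positive density on $G/H$,
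and $\pi$ denotes the quasi-regular unitary representation on $L^2(G/H)$.
The restricted spectral gap is proved in Section 4, and stationary measures are
treated in Section 5.

\section{The Restricted Spectral Gap}

\subsection{A uniform gap}
It is convenient to work with a local version of the essential norm.

\begin{defn}
For a finitely supported probability measure $\mu$ on $G$, let
$\pi(\mu)=\sum_g\mu(g)\pi(g)$ and
$$
    \|\mu\|_\loc:=\sup\,\limsup_{i\to\infty}\|\pi(\mu)f_i\|_2 .
$$
The supremum is over all sequences $(f_i)$ in the unit ball of $L^2(G/H)$ that
tend weakly to $0$ and are supported in a common compact set.
\end{defn}

The operator $\pi(\mu)$ maps such a sequence to another one, so
$\|\mu*\mu'\|_\loc\le\|\mu\|_\loc\|\mu'\|_\loc$. If $G/H$ is compact,
$\|\mu\|_\loc$ is the essential norm of $\pi(\mu)$.

\begin{thm}\label{thm:gap}
There is $c>0$, depending only on $G$, with the following property.
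If $0<t\le\frac12$ and $\mu(g)\ge p>0$ for all $g\in T_t\cup\{e\}$, then
$$
       \|\mu\|_\loc\le1-cp^2 .
$$
The same holds with $T_t^{-1}$ in place of $T_t$.
\end{thm}

\begin{proof}
Choose a nonnegative $\psi\in C_c^\infty(G)$ of integral $1$, supported in $B_\d$,
where $\d=e^{-C\log^2(1/t)}$ is the scale in \eqref{eq:main}.
Let $V=\int_G\psi(g)\pi(g)\,dg$. Then
$$
    \|f-Vf\|_2\le\o(f,\d)\le C\o(f;T_t)=C\o(f;T_t^{-1}).
$$
It follows that
\begin{align*}
 \|f\|_2^2-\|\pi(\mu)f\|_2^2
   &=\frac12\sum_{g,h}\mu(g)\mu(h)\|\pi(g)f-\pi(h)f\|_2^2\\
   &\ge p^2\o(f;T_t)^2\ge p^2C^{-2}\|f-Vf\|_2^2 .
\end{align*}
The operator $V$ has a smooth, properly supported kernel on $G/H$. It is therefore
compact on the functions supported in a given compact set. Thus $\|Vf_i\|_2\to0$
for each sequence in the definition of $\|\mu\|_\loc$, and
$\|\mu\|_\loc^2\le1-p^2C^{-2}$.
\end{proof}

\subsection{Sets of bounded size}
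We can now give the bounded form of \eqref{eq:BIS}, which is the case $H=\{e\}$ and
$r=\frac12$ of the next statement.

\begin{cor}\label{cor:BIS}
Let $G$ be a connected simple Lie group of real rank at least two, and let $0<r<1$.
There is $k=k(G,r)$ such that every neighborhood $O$ of the identity contains a set
$T$, with $|T|\le k$, having the following property. For each closed subgroup $H$
and each relatively compact measurable $B\subset G/H$, there is a finite
dimensional space $W\subset L^2(B)$ for which
$$
     \|\pi(\mu_T)f\|_2\le r\|f\|_2,\qquad f\in L^2(B)\ominus W .
$$
If $G=SL_n(\RR)$ and $R$ is a dense unital subring of $\RR$, then $T$ can be chosen
in $SL_n(R)$.
\end{cor}

\begin{proof}
We may assume that $O$ is open. Let $S_t=T_t\cup\{e\}$. By Theorem \ref{thm:gap},
the uniform probability measures on $S_t$ and on $S_t^{-1}$ have local norm at most
some $\beta<1$ that depends only on $G$. Fix $q$ with $\beta^q<r$.

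Choose $t_1,\ldots,t_q$ successively so small that the multiplication map on
$S_{t_1}\times\cdots\times S_{t_q}$ is injective and has its image $T$ in $O$.
This is possible because $S_t$ shrinks to $\{e\}$. The size of $T$ is bounded in
terms of $G$ and $r$. The uniform measure on $T$ is the convolution of the uniform
measures on the $S_{t_i}$, and similarly for $T^{-1}$. Hence
$\|\mu_T\|_\loc\le\beta^q<r$.

If no space $W$ existed, we could select an orthonormal sequence $(f_i)$ in $L^2(B)$
with $\|\pi(\mu_T)f_i\|_2>r$, which contradicts this bound. For the last assertion,
use the matrices \eqref{eq:ab} with $t_i\in R$.
\end{proof}

\section{Smoothness of Stationary Measures}

Assume now that $G/H$ is compact, for example a flag variety. A probability measure
$\nu$ on $G/H$ is $\mu$-stationary if $\sum_g\mu(g)g_*\nu=\nu$. The passage from an
essential norm bound to smoothness follows the scheme of \cite{Bo,BQ}. What is new
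is that the bound stays uniform while the distortion of the maps tends to zero.

\begin{thm}\label{thm:stationary}
There is $c=c(G,H)>0$ with the following property. Let $0<t\le c$, and let $\mu$
be the uniform probability measure on $T_t$ or on $T_t\cup T_t^{-1}$. Then every
$\mu$-stationary probability measure on $G/H$ has a density of class
$C^{\lfloor c/t\rfloor}$.
\end{thm}

\begin{proof}
Let $\bar\mu=\frac12(\d_e+\mu)$, which has the same stationary measures as $\mu$.
By Theorem \ref{thm:gap}, the essential norm of $\pi(\bar\mu)$ is at most some
$\beta<1$ independent of $t$.

Fix a Riemannian metric on $G/H$, use its volume $dx$ to identify functions with
distributions, and let $\Lambda=(I-\Delta)^{1/2}$. Push-forward by $g$ is the
operator $g_*=\kappa_g^{1/2}\pi(g)$, where $\kappa_g$ is the density of $g_*dx$.
Put $P=\sum_g\bar\mu(g)g_*$. For an even integer $s$ of either sign,
$$
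  \Lambda^sg_*\Lambda^{-s}=A_g\pi(g),\qquad
  A_g:=\Lambda^s\kappa_g^{1/2}\pi(g)\Lambda^{-s}\pi(g)^{-1}.
$$
Here $A_g$ is a classical pseudodifferential operator of order $0$ with principal
symbol $\kappa_g(x)^{1/2}(|\xi|/|g^*\xi|)^s$. For $g\in B_{Ct}$, the logarithm of
this symbol is at most $C(1+|s|)t$ in absolute value.

On a closed manifold, the essential norm on $L^2$ of such an operator equals the
maximum modulus of its principal symbol \cite{Se}. Applying this to $A_g-I$, we
find that the essential norm of $P$ on the Sobolev space $H^s$ is at most
\begin{equation}\label{eq:ess}
      \beta+e^{C(1+|s|)t}-1 .
\end{equation}

Let $s$ be the least even integer with $s\ge\lfloor c/t\rfloor+\dim G/H$. If $c$ is
small, then \eqref{eq:ess} is less than $1$ for $0<t\le c$. Thus $I-P$ is Fredholm
of index $0$ on both $H^s$ and $H^{-s}$. With $P'$ denoting the transpose of $P$,
\begin{align*}
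  \dim\ker(I-P)|_{H^s}&=\dim\ker(I-P')|_{H^{-s}}\\
     &\ge\dim\ker(I-P')|_{H^s}=\dim\ker(I-P)|_{H^{-s}} .
\end{align*}
Since $H^s\subset H^{-s}$, the two kernels of $I-P$ coincide. A stationary measure
lies in $H^{-s}$ and is fixed by $P$, so it lies in $H^s$. By the Sobolev embedding
theorem, $H^s\subset C^{\lfloor c/t\rfloor}$.
\end{proof}

\begin{exam}
Choose independently, with equal probabilities, one of the matrices
$$
  \begin{pmatrix}1&t&0\\0&1&t\\0&0&1\end{pmatrix},\qquad
  \begin{pmatrix}1&0&0\\0&1&0\\t&0&1\end{pmatrix}.
$$
For every sufficiently small real $t>0$, the stationary measures of this random
walk on the projective plane and on the variety of flags in $\RR^3$ have densities
of class $C^{\lfloor c/t\rfloor}$.
\end{exam}

\part{Sharpness of the Scale}

In this part $G=SL_n(\RR)$, $n\ge3$, $\pi$ is the left regular representation, and
$|A|$ denotes the Haar measure of a measurable set $A$. We show that the scale in
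\eqref{eq:main} must be smaller than every power of $t$.

\section{Upper Bounds for the Scale}

\begin{thm}\label{thm:sharp}
Let $C_0\ge1$ and $0<\d\le1$. Suppose that a finite set $T\subset G$ satisfies
\begin{equation}\label{eq:hyp}
    \o(f,\d)\le C_0\,\o(f;T),\qquad f\in L^2(G).
\end{equation}
\begin{enumerate}[\rm(i)]
\item If $T\subset B_t$ has at most $k$ elements, then for every integer $D\ge1$
we have $\d\le t^D$ whenever $t<t_0(n,k,C_0,D)$.
\item If $T=\{a_t,b_t\}$ and $t<t_0(n,C_0)$, then
$$
    \d\le\exp\Big(-c\,\frac{\log^2(1/t)}{\log\log(1/t)}\Big),\qquad c=c(n)>0 .
$$
\end{enumerate}
\end{thm}

The proof compares the growth forced by \eqref{eq:hyp} with a count of Taylor
polynomials. Put $S=T\cup\{e\}$ and $\gamma=1/(2C_0^2)$.

\begin{lem}\label{lem:growth}
If \eqref{eq:hyp} holds, then for every compact $A\subset G$ with $|A|>0$ and every
$\ell\ge1$,
$$
     |S^\ell A|\ge\min\{(1+\gamma)^\ell|A|,\ \tfrac12|B_\d|\}.
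$$
\end{lem}

\begin{proof}
Suppose that $|A|\le\frac12|B_\d|$. Since $G$ is unimodular,
$\int_G|gA\cap A|\,dg=|A|^2$. Hence $|gA\cap A|\le\frac12|A|$ for some $g\in B_\d$,
and $\o(1_A,\d)^2\ge|A|$. By \eqref{eq:hyp}, some $g\in T$ satisfies
$$
   2|gA\setminus A|=\|1_{gA}-1_A\|_2^2\ge|A|/C_0^2 .
$$
Thus $|SA|\ge(1+\gamma)|A|$. The lemma follows by iteration, since the sets $S^iA$
increase with $i$.
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{thm:sharp}.}
In both cases every $g\in S$ has the form $I+tM_g$ with $\|M_g\|\le2$. Expanding a
product of $\ell$ elements of $S$, we obtain
$$
    w=I+\sum_{j\ge1}t^jW_j,\qquad \|W_j\|\le(2\ell)^j .
$$
Assume that $4\ell^2t\le1$. Then $2\ell t\le\sqrt t\le\frac12$, so that $\|w\|\le2$
and $\|w^{-1}\|\le2^{n-1}$. Moreover, for each integer $D\ge1$, the terms with
$j\ge2D$ have total norm at most $2t^D$.

Let $R$ be an upper bound for the number of values taken by $(W_1,\ldots,W_{2D-1})$.
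The set $S^\ell B_{t^D}$ is covered by at most $R$ left translates of
$\{g:\|g-I\|\le Ct^D\}$, and so
$$
      |S^\ell B_{t^D}|\le C_1R\,|B_{t^D}|,\qquad C_1=C_1(n).
$$
The measure of $B_r$ is comparable to $r^{n^2-1}$ for $r\le1$. Therefore Lemma
\ref{lem:growth} yields the implication
\begin{equation}\label{eq:impl}
      (1+\gamma)^\ell>C_1R\quad\Longrightarrow\quad \d\le CR\,t^D .
\end{equation}

(i) The matrix $W_j$ is determined by the multiplicities with which the at most
$(k+1)^j$ ordered products of $j$ matrices $M_g$ occur in it. Each multiplicity is at
most $\ell^j$. Hence $R$ can be taken to be a polynomial in $\ell$ that depends only
on $k$ and $D$. We can thus fix $\ell=\ell(n,k,C_0,D)$ so that \eqref{eq:impl}
applies for all small $t$. Using this with $D+1$ in place of $D$ proves (i).

(ii) Now the $W_j$ are integer matrices, and we may take $R=(6\ell)^{4n^2D^2}$. Let
$$
   D=\Big\lfloor c\,\frac{\log(1/t)}{\log\log(1/t)}\Big\rfloor,\qquad \ell=D^3 .
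$$
For small $t$ we have $4\ell^2t\le1$ and $(1+\gamma)^\ell>C_1R$. If $c=c(n)$ is
small, then also $R\le t^{-D/2}$. Hence $\d\le Ct^{D/2}$ by \eqref{eq:impl}, which
proves (ii). \qed

\begin{rem}
If $T$ has one element, then $|S^\ell A|\le(\ell+1)|A|$, and Lemma \ref{lem:growth}
fails for sets $A$ of small measure. So the number two in Theorem \ref{thm:two} is
the least possible. We do not know whether the factor $\log\log(1/t)$ that separates
Theorem \ref{thm:two} from Theorem \ref{thm:sharp}(ii) can be removed.
\end{rem}

\end{document}
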